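\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\<{\langle}\def\>{\rangle}
\def\d{\mathrm{d}}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}
\def\F{\mathcal F}\def\LL{\mathbb L}\def\ee{\varepsilon}
\allowdisplaybreaks[1]

\title{{\bf SPDE in Hilbert Space with Arbitrary Maximal Monotone Drift}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\d X+A(X)\d t\ni B(X)\d W$ is well posed for every maximal
monotone operator $A$ on a separable Hilbert space, provided that
$\|B(x)-B(y)\|^2\le2\theta\<Ax-Ay,x-y\>+K|x-y|^2$ for some $\theta<1$.
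No Gelfand triple, coercivity, growth bound, compactness or interior point of
the domain is needed. For $\theta=1$ there may be no solution. The theorem
extends to locally monotone coefficients. Solutions are characterized by
testing against constants, are limits of the implicit Euler scheme, and are
stable under graph convergence. Applications include stochastic gradient flows
of general convex functionals, wave equations with friction, perfect
plasticity and viscoplastic fluids.
\end{abstract}

\section{Introduction}

Let $(H,\<\cdot,\cdot\>,|\cdot|)$ and $U$ be separable real Hilbert spaces, and
let $(L_2(U;H),\|\cdot\|)$ be the space of Hilbert--Schmidt operators. Let $W$
be a cylindrical Wiener process on $U$, defined on a filtered probability space
$(\Omega,\F,\F_t,\P)$ satisfying the usual conditions. We identify a possibly
multivalued operator with its graph $A\subset H\times H$ and assume that its
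domain $D(A)$ is not empty. Given $B:D(A)\to L_2(U;H)$ and $T>0$, we consider
\begin{equation}\label{SEE}
\d X_t+A(X_t)\,\d t\ni B(X_t)\,\d W_t,\quad t\in[0,T],\qquad X_0=\xi.
\end{equation}
Throughout, $\xi\in L^2(\Omega,\F_0,\P;H)$ takes values in $\overline{D(A)}$.

For $B=0$ there is a complete theory. By the work of Minty \cite{Mi} and
K\=omura \cite{Ko}, every maximal monotone operator generates a contraction
semigroup (see \cite{Br}). Its trajectories are limits of the implicit Euler
scheme \cite{CL}, are characterized by B\'enilan's inequalities \cite{Be}, and
depend continuously on the graph \cite{BP}.

The known results with noise require more structure, and they fall roughly into
three groups. The variational approach of Pardoux \cite{Pa} and
Krylov--Rozovskii \cite{KR} assumes coercivity and a matching growth bound on a
Gelfand triple. Liu and R\"ockner \cite{LR} extended it to locally monotone
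coefficients; for later developments see \cite{AV,MS,RSZ}. The second group
starts from the Skorokhod problem \cite{Ta,Ce} and assumes that the domain has
an interior point in a suitable topology \cite{Ra,Zh,LLZ}. The third treats
subdifferentials and related singular drifts by stochastic variational
inequalities or by regularization \cite{BeR,BDR1,BR,GT1,GT2}. There uniqueness
rests on additional a priori estimates, which require the noise to be
compatible with the drift.

The closest result to ours is that of R\u a\c scanu \cite{Ra}. He assumes that
$\<a,x-x_0\>$ controls, up to lower order terms, the norm of $a\in A(x)$ in the
dual of an auxiliary Banach space. He solves the equation pathwise for noise in
that space, and reaches Lipschitz noise in $H$ by approximation. To our
knowledge, well-posedness for a general maximal monotone operator in infinite
dimensions has remained open, even for additive noise.

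The aim of this paper is to show that none of the additional structure is
needed. We also allow noise of the same order as the drift, and local
monotonicity in the sense of \cite{LR}. Unlike in \cite{KR,LR}, our
coefficients do not depend on $(t,\omega)$.

We now state the conditions. Suppose there are $x_*\in H$ and $K\ge0$ such that
$$e(x,a):=2\<a,x-x_*\>+K(1+|x|^2)\ge0,\qquad (x,a)\in A,$$
and consider the following assumptions.
\begin{enumerate}
\item[$(H0)$] (Normalization) $\mathcal D:=\mathrm{span}\{y-y':y,y'\in D(A)\}$
is dense in $H$.
\item[$(H1)$] (Range) $\{x+ha:(x,a)\in A\}=H$ for all sufficiently small $h>0$.
\item[$(H2)$] (Local monotonicity) For all $(x,a),(y,z)\in A$,
$$\|B(x)-B(y)\|^2\le2\<a-z,x-y\>+\rho(y,z)|x-y|^2,$$
where $0\le\rho(y,z)\le\gamma(|y|)(1+e(y,z))$ for some increasing function
$\gamma:[0,\infty)\to[0,\infty)$.
\item[$(H3)$] (Parabolicity) There is $\kappa>0$ such that
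$(1+\kappa)\|B(x)\|^2\le e(x,a)$ for all $(x,a)\in A$.
\end{enumerate}

\begin{rem}\label{R1}
(1) Suppose that $A+\mu I$ is maximal monotone for some $\mu\ge0$. Then $(H1)$
is Minty's theorem, and $(H0)$ is no restriction. Indeed, after a translation
$D(A)\subset H_0:=\overline{\mathcal D}$, and maximality gives
$A(x)+H_0^\perp=A(x)$. Thus the resolvents do not see the component of the noise
in $H_0^\perp$. We then read \eqref{SEE} in $H_0$, with $A$ and $B$ projected
onto $H_0$.

(2) Condition $(H3)$ involves no norm stronger than that of $H$. If $B$ has
linear growth, it holds after enlarging $K$.
\end{rem}

Even for linear $A$, a solution need not take values in $D(A)$, and its drift
need not have finite variation. We therefore use a stochastic version of
B\'enilan's definition. Let $\LL$ be the Hilbert space of progressively
measurable processes in $L^2(\Omega\times[0,T];L_2(U;H))$. For $(y,z)\in A$ put
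\begin{align*}
g^{y,z}(x,b)&=\|b\|^2-\|b-B(y)\|^2-2\<z,x-y\>+\rho(y,z)|x-y|^2,\\
\Lambda^{y,z}_t(X,b)&=|X_0-y|^2-|X_t-y|^2+\int_0^tg^{y,z}(X_s,b_s)\d s
+2\int_0^t\<X_s-y,b_s\d W_s\>.
\end{align*}
Both expressions are affine in $b$.

\begin{defn}\label{D1}
A solution of \eqref{SEE} is a pair $(X,b)$, where $b\in\LL$ and $X$ is a
continuous adapted $H$-valued process with $X_0=\xi$ and
$\E\sup_t|X_t|^2<\infty$, such that for every $(y,z)\in A$ the process
$\Lambda^{y,z}(X,b)$ is almost surely nondecreasing.
\end{defn}

If $\d X+a\,\d t=B(X)\d W$ with $a\in A(X)$, then It\^o's formula gives
\begin{equation}\label{strong}
\frac{\d}{\d t}\Lambda^{y,z}(X,B(X))
=2\<a-z,X-y\>+\rho(y,z)|X-y|^2-\|B(X)-B(y)\|^2\ge0.
\end{equation}
So square integrable classical solutions are solutions in this sense. The same
holds for variational solutions (see the Appendix).

The implicit Euler scheme with step $h$ is given by $x_0=\xi$, $b_0=0$ and
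\begin{equation}\label{Euler}
x_k+ha_k=x_{k-1}+b_{k-1}(W_{kh}-W_{(k-1)h})+\epsilon_k,\qquad
(x_k,a_k)\in A,\quad b_k=B(x_k).
\end{equation}
Here $x_k,a_k,b_k$ are $\F_{kh}$-measurable and $|\epsilon_k|\le h^2$. The
errors $\epsilon_k$ allow us to round the right-hand side to a countable dense
set, so such a scheme exists by $(H1)$.

Our main result is the following.

\begin{thm}\label{T1}
Suppose that $(H0)$--$(H2)$ hold.

{\rm(1)} Equation \eqref{SEE} has at most one solution $(X,b)$. If it exists,
there are adapted step processes $(Y^n,z^n)$ with values in $A$ such that
\begin{equation}\label{limit}
\sup_t|Y^n_t-X_t|+\int_0^T\|B(Y^n_t)-b_t\|^2\d t
+\sup_t\Big|X_t+\int_0^tz^n_s\d s-\xi-\int_0^tb_s\d W_s\Big|\to0
\end{equation}
in probability. In particular $X_t\in\overline{D(A)}$, and $b=\bar B(X)$ for
every extension $\bar B$ of $B$ with closed graph.

{\rm(2)} If $(H3)$ also holds, then the solution exists, and
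\begin{equation}\label{bound}
\E\sup_t|X_t|^2+\E\int_0^T\|b_t\|^2\d t\le C(1+\E|\xi|^2)
\end{equation}
with $C=C(x_*,K,\kappa,T)$. The scheme \eqref{Euler} satisfies
$\max_{kh\le T}|x_k-X_{kh}|\to0$ in probability as $h\to0$. The solutions form a
Feller Markov family on $\overline{D(A)}$. If $\rho$ is constant, two solutions
satisfy $\E|X_t-X'_t|^2\le \exp(\rho t)\,\E|X_0-X'_0|^2$.

{\rm(3)} Let $(X^n,b^n)$ be solutions for coefficients $(A_n,B_n,\rho_n)$.
Assume that $X^n_0\to\xi$ in $L^2$ and that the left-hand side of \eqref{bound}
is bounded along this sequence. Assume also that for each $(y,z)\in A$ there
are $(y_n,z_n)\in A_n$ with
$$(y_n,z_n,B_n(y_n))\to(y,z,B(y)),\qquad\limsup_n\rho_n(y_n,z_n)\le\rho(y,z).$$
Then \eqref{SEE} has a solution $(X,b)$, and $\sup_t|X^n_t-X_t|\to0$ in
probability. If $\rho$ is constant, also $X^n_t\to X_t$ in $L^2(\Omega;H)$ for
each $t$.
\end{thm}

\begin{cor}\label{C1}
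Let $A+\mu I$ be maximal monotone for some $\mu\ge0$, normalized as in
Remark \ref{R1}. Suppose that
\begin{equation}\label{theta}
\|B(x)-B(y)\|^2\le2\theta\<a-z,x-y\>+K|x-y|^2,\qquad(x,a),(y,z)\in A.
\end{equation}
If $0<\theta<1$, then \eqref{SEE} has a unique solution and all conclusions of
Theorem \ref{T1} hold. This covers every Lipschitz map $B$. For $\theta=1$ there
is an example with $A$ linear and self-adjoint, $K=0$ and $\xi=0$ which has no
solution on any time interval.
\end{cor}

\begin{rem}
(1) Every pair $(A,B)$ satisfying \eqref{theta} with $0<\theta<1$ has an
extension to which the corollary applies. With $\tilde a=a+Kx/(2\theta)$,
inequality \eqref{theta} says that
$x+\tilde a\mapsto(x-\tilde a,\sqrt{2/\theta}\,B(x))$ is nonexpansive.
Kirszbraun's theorem extends this map to $H$.

(2) In Theorem \ref{T1}(3) the limit operator must satisfy $(H0)$ in the space
where the $X^n$ live. The modulus of reflected Brownian motion in the wedge
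$\{|x_2|\le x_1/n\}$ is a two-dimensional Bessel process for every $n$. Hence
these processes do not converge to reflected Brownian motion on the limiting
half-line.
\end{rem}

The proof starts from an observation. Although $D(A)$ may have no interior,
finitely many of its points span a polytope with nonempty relative interior.
The estimate of Tanaka and C\'epa \cite{Ta,Ce} then bounds the variation of the
drift in the directions of this polytope, and such directions are dense. We
project the noise onto these directions, smooth it in time, and solve the
resulting deterministic equation. The main step, Lemma \ref{L3}, compares the
process so obtained with an arbitrary approximate solution. Its right-hand side
is affine in the approximate solution, so weak compactness suffices to pass to
the limit. This last idea goes back to Minty and to \cite{KR}, and the
exponential weight that absorbs $\rho$ is the one used in \cite{LR}.

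\section{Proof of the main theorem}

We assume $(H0)$--$(H2)$. Condition $(H3)$ is used only in Lemma \ref{L5}. A
sequence of processes $r^n$ is called \emph{negligible} if
$\E\sup_t|r^n_t|\to0$.

\begin{defn}\label{D2}
Let $X^n$ be adapted c\`adl\`ag processes and $b^n\in\LL$. We call $(X^n,b^n)$
an \emph{approximating sequence} if $X^n_0\to\xi$ in $L^2$,
$$\sup_n\Big(\E\sup_t|X^n_t|^2+\E\int_0^T\|b^n_t\|^2\d t\Big)<\infty,$$
and there are adapted c\`adl\`ag processes $\pi^n\ge0$ with
$\E\int_0^T\pi^n_t\d t\to0$ such that, for every $(y,z)\in A$,
\begin{equation}\label{approx}
\Lambda^{y,z}(X^n,b^n)=\pi^n+L^n+r^n.
\end{equation}
Here $L^n$ is adapted, c\`adl\`ag and nondecreasing, $L^n_0=0$, and $r^n$ is
negligible. The processes $L^n$ and $r^n$ may depend on $(y,z)$, but $\pi^n$
may not.
\end{defn}

A solution gives a constant approximating sequence. We shall prove that every
approximating sequence converges.

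Given $y_1,\dots,y_j\in D(A)$, we call $F=\mathrm{span}\{y_i-y_1\}$ an
\emph{admissible space}, and write $P_F$ for the orthogonal projection onto it.
The points $y_i$ are regarded as part of the data of $F$. By $(H2)$ there is
$K_F$ such that
$$e_i(x,a):=2\<a,x-y_i\>+K_F(1+|x|^2)\ge0,\qquad(x,a)\in A,\quad i\le j.$$
Put $e_F=\sum_ie_i$. Since $2\<a,y_i-y_1\>=e_1-e_i$, we have
\begin{equation}\label{dir}
|P_Fa|\le C_F\,e_F(x,a),\qquad(x,a)\in A.
\end{equation}

\begin{lem}\label{L1}
Let $(X^n,b^n)$ be an approximating sequence and let $F$ be admissible. Then
\begin{equation}\label{decomp}
P_FX^n_t=P_FX^n_0+\int_0^tP_Fb^n_s\d W_s-\eta^n_t+q^n_t,
\end{equation}
where $q^n$ is negligible, and $\eta^n$ is adapted and c\`adl\`ag with
$\eta^n_0=0$ and $\sup_n\E\,\mathrm{Var}_{[0,T]}\,\eta^n<\infty$. For a
solution one can take $q^n=0$.
\end{lem}

\begin{proof}
We have $|g^{y,z}(x,b)|\le C_{y,z}(1+|x|^2+\|b\|)$. The stochastic integral in
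$\Lambda^{y,z}$ is a martingale by the Burkholder--Davis--Gundy inequality.
Since $\pi^n\ge0$, \eqref{approx} gives $\sup_n\E L^n_T<\infty$.

For $(y,z),(y',z')\in A$ we have the identity
$$\Lambda^{y,z}_t-\Lambda^{y',z'}_t
=2\Big\<X^n_t-X^n_0-\int_0^tb^n\d W,\,y-y'\Big\>
+\int_0^t(g^{y,z}-g^{y',z'})(X^n,b^n)\d s.$$
When we insert \eqref{approx}, the process $\pi^n$ cancels. Taking $y=y_i$ and
$y'=y_1$ proves the claim.
\end{proof}

Next we construct the test processes. For $\tau>0$ and $s_1\in(0,\tau]$ we use
the grid $s_0=0$, $s_k=s_1+(k-1)\tau$. We write $[t]=s_k$ for
$t\in[s_k,s_{k+1})$. Sums over $k$ are restricted to $s_k\le T$.

The parameters will be chosen in the order $\ee,F,\delta,\tau,s_1$. Constants
$C$ depend on none of them. Constants $C_F$ may depend on $\ee$ and $F$, and
constants $C_\delta$ may also depend on $\delta$. All of them are at least $1$
and are independent of $\tau$, $s_1$ and $n$.

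\begin{lem}\label{L2}
Let $b\in\LL$ and $\ee\in(0,1)$. There is an admissible space $F$ with the
following property. For every sufficiently small $\delta>0$ there is
$c\in\LL$, with values in $L_2(U;F)$ and with $\int_0^T\|c\|^2\d t$ bounded,
such that
$$\E\int_0^T\|b_t-c_t\|^2\d t\le\ee.$$
Moreover, for all sufficiently small $\tau$ and all $s_1$, there is an adapted
process $(Y,z)$ which takes finitely many values in $A$, equals $(Y_k,z_k)$ on
$[s_k,s_{k+1})$, and for which
$$Z_t:=Y_0+\int_0^tc_s\d W_s-\tau\sum_{0<s_k\le t}z_k$$
satisfies
\begin{enumerate}
\item[{\rm(a)}] $\E|Y_0-\xi|^2\le\ee$, $Z_t-Y_t\in F$ and $|Z_t-Y_t|\le\delta$;
\item[{\rm(b)}] $|Y_k|+|z_k|+\rho(Y_k,z_k)\le C_\delta$ and
$|Y_k-Y_{k-1}|\le C_\delta\tau$;
\item[{\rm(c)}] $\E\,\tau\sum_ke_F(Y_k,z_k)\le C_F$;
\item[{\rm(d)}] $\E\sup_t|Y_t|^2+\E\,\tau\sum_ke(Y_k,z_k)\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an $\F_0$-measurable pair $(Y_0,z_0)\in A$ with finitely many values and
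$\E|Y_0-\xi|^2\le\ee$. By $(H0)$ we can choose $F$ with
$\E\int_0^T\|b-P_Fb\|^2\d t\le\ee/2$.

Let $M'=\int_0^\cdot P_Fb\,\d W$. For $R,\vartheta>0$ let $\sigma$ be the first
time $t$ at which
$$|M'_t|\ge R,\quad\text{or}\quad\int_0^t\|b\|^2\d s\ge R,\quad\text{or}\quad
|M'_t-M'_{\vartheta\lfloor t/\vartheta\rfloor}|\ge\delta/8.$$
Then $\P(\sigma<T)\to0$ as $R\to\infty$ and $\vartheta\to0$. Hence
$c=1_{[0,\sigma]}P_Fb$ has the required properties for suitable $R$ and
$\vartheta$. Put $M=\int_0^\cdot c\,\d W$.

Fix a finite $\delta/8$-net of the ball of radius $R$ in $F$. Let $m=0$ on
$(-\infty,\vartheta]$. For $l\ge1$ let $m((l+1)\vartheta)$ be the first point of
the net within $\delta/8$ of $M_{l\vartheta}$, and interpolate linearly. The
process $m$ is adapted, has finitely many possible paths on $[0,T]$, and
satisfies $|M-m|\le\delta/2$.

Put $f_0=0$ and $f_k=(m(s_k)-m(s_{k-1}))/\tau$. For $k\ge1$ this is the mean of
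$m'$ over $[s_k-\tau,s_k]$, so
$$\max_k|f_k|+\sum_{k\ge1}|f_k-f_{k-1}|\le C_\delta.$$
By $(H1)$ we can successively choose $(Y_k,z_k)\in A$ with
\begin{equation}\label{scheme}
Y_k+\tau z_k=Y_{k-1}+\tau f_k.
\end{equation}
Only finitely many right-hand sides occur, and we fix one choice for each. Then
$(Y,z)$ is adapted and $Z_t-Y_t=M_t-m([t])$. This gives (a) for small $\tau$.

To prove (b), multiply \eqref{scheme} by $2(Y_k-x_*)$. The discrete Gronwall
lemma gives, for every $\omega$,
$$\max_k|Y_k|+\tau\sum_ke(Y_k,z_k)\le C_\delta.$$
Write $\rho_k=\rho(Y_k,z_k)$ and $v_k=f_k-z_k$. The bound on $\rho$ in $(H2)$
yields
\begin{equation}\label{rho}
\tau\sum_k\rho_k\le C_\delta,\qquad\rho_k\le C_\delta(1+|v_k|).
\end{equation}
Since $Y_k-Y_{k-1}=\tau v_k$, condition $(H2)$ for the pairs $(Y_k,z_k)$ and
$(Y_{k-1},z_{k-1})$ implies
$$(1-\tau\rho_{k-1}/2)|v_k|\le|v_{k-1}|+|f_k-f_{k-1}|.$$
If $\tau\rho_l\le1$ for all $l<k$, it follows that
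$$|v_k|\le\Big(|z_0|+\sum_{l\ge1}|f_l-f_{l-1}|\Big)\exp\Big(\tau\sum_l\rho_l\Big).$$
The right-hand side is bounded independently of $k$ and $\tau$. By \eqref{rho},
also $\tau\rho_k\le1$ if $\tau$ is small. Thus (b) follows by induction.

For (c) and (d), let $o\in H$. At $s_k$, $k\ge1$, the process $|Z-o|^2$ jumps by
at most $-2\tau\<z_k,Z_{s_k}-o\>$. By It\^o's formula and (a),
\begin{equation}\label{energyZ}
\begin{split}
|Z_t-o|^2+2\tau\sum_{0<s_k\le t}\<z_k,Y_k-o\>
\le{}&|Y_0-o|^2+\int_0^t\|c\|^2\d s+2\int_0^t\<Z-o,c\,\d W\>\\
&+2\delta\tau\sum_{0<s_k\le t}|P_Fz_k|.
\end{split}
\end{equation}
Sum this over $o=y_1,\dots,y_j$, add $jK_F\tau\sum_{0<s_k\le t}(1+|Y_k|^2)$ to
both sides, and take expectations. If $\delta$ is small in terms of $F$, the
last term of \eqref{energyZ} is absorbed by the left-hand side, thanks to
\eqref{dir}. Since $\|c\|\le\|b\|$ and $|Y|\le|Z|+1$, Gronwall's lemma gives
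(c). The term $k=0$ is at most $1$ for small $\tau$.

Finally take $o=x_*$. By \eqref{dir} and (c), the last term of \eqref{energyZ}
has expectation at most $1$ for small $\delta$. Gronwall's lemma and the
Burkholder--Davis--Gundy inequality now give (d), with a constant that does not
depend on $F$.
\end{proof}

To such a test process we attach the weight
$$w_t=\exp\Big(-2\int_0^t\rho(Y_s,z_s)\d s\Big).$$
By (d) and $(H2)$ there is a function $p$, independent of all the parameters,
such that
\begin{equation}\label{weight}
\P(w_T\le u)\le p(u),\qquad\lim_{u\downarrow0}p(u)=0.
\end{equation}

\begin{lem}\label{L3}
Let $(X^n,b^n)$ be an approximating sequence and let $c,Y,z,Z$ be as in
Lemma \ref{L2}, for an arbitrary $b\in\LL$. Then, as $n\to\infty$ and uniformly
over stopping times $\sigma\le T$,
\begin{align*}
\E\,w_\sigma|X^n_\sigma-Z_\sigma|^2\le{}&
\E\int_0^\sigma w_t\big(\|b^n_t-c_t\|^2-\|b^n_t-B(Y_t)\|^2\big)\d t\\
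&+2\E\int_0^\sigma w_t\<z_t,X^n_{[t]}-X^n_t\>\d t
+\ee+C_F\delta+C_\delta\tau+o(1).
\end{align*}
\end{lem}

\begin{proof}
We drop the index $n$. Put $N=Z-Y$, $\rho_t=\rho(Y_t,z_t)$ and
$\Phi=|X-Z|^2+\pi$. Let $S=P_FX-q$, which is a semimartingale by
\eqref{decomp}.

Consider one cell of the grid. On each of the finitely many events
$\{(Y_k,z_k)=(y,z)\}\in\F_{s_k}$ we use \eqref{approx} for that pair $(y,z)$.
Since $N$ takes values in $F$,
$$\Phi+r+2\<q,N\>=\big(|X-y|^2+\pi+r\big)-2\<S-y,N\>+|N|^2.$$
By \eqref{approx}, the first bracket has differential
$$g^{y,z}(X,b)\d t+2\<X-y,b\,\d W\>-\d L.$$
Inside the cell $\d N=c\,\d W$ and $\d S=P_Fb\,\d W-\d\eta$. The
finite-dimensional product rule therefore gives
\begin{equation}\label{cell}
\begin{split}
\d\big(\Phi+r+2\<q,N\>\big)\le{}&
\big(\|b-c\|^2-\|b-B(Y)\|^2-2\<z,X-Y\>+\rho_t|X-Y|^2\big)\d t\\
&+2\<N,\d\eta\>+2\<X-Z,b\,\d W\>-2\<S-Z,c\,\d W\>.
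\end{split}
\end{equation}
The two stochastic integrals are martingales. For the second one we use
$\E\sup_t|S_t|<\infty$ and the boundedness of $\int_0^T\|c\|^2\d t$.

We apply \eqref{cell} on $(s_{k-1},s_k]$, including the jumps of $X$, $\pi$,
$r$, $q$ and $\eta$ at $s_k$, and only afterwards let $Z$ jump by $-\tau z_k$.
This last jump changes $\Phi$ by
\begin{equation}\label{jump}
2\tau\<z_k,X_{s_k}-Z_{s_k}\>-\tau^2|z_k|^2
\le2\tau\<z_k,X_{s_k}-Y_k\>+2\delta\tau|P_Fz_k|.
\end{equation}

Now apply the product rule with $w$, sum \eqref{cell} and \eqref{jump} up to
time $\sigma$, and take expectations. There are finitely many cells and values
$(y,z)$, so all terms containing $r$ or $q$ contribute $o(1)$. Also
$\E\Phi_0\le\ee+o(1)$, because $\pi_0=-r_0$. The terms with $\rho_t$ satisfy
$$\int_0^\sigma w_t\rho_t\big(|X_t-Y_t|^2-2\Phi_t\big)\d t
\le2\delta^2\int_0^Tw_t\rho_t\d t\le\delta^2.$$
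By Lemma \ref{L1}, \eqref{dir} and Lemma \ref{L2}(c), the terms
$2\<N,\d\eta\>$ and $2\delta\tau|P_Fz_k|$ contribute at most $C_F\delta$.
Finally, by Lemma \ref{L2}(b),
$$\Big|\tau\sum_{0<s_k\le\sigma}w_{s_k}\<z_k,X_{s_k}-Y_k\>
-\int_0^\sigma w_t\<z_t,X_{[t]}-Y_t\>\d t\Big|
\le C_\delta\tau\Big(1+\sup_t|X_t|\Big).$$
Combining this with the term $-2\<z,X-Y\>$ in \eqref{cell}, and using
$\pi_\sigma\ge0$, we obtain the assertion.
\end{proof}

\begin{lem}\label{L4}
Let $(X^n,b^n)$ be an approximating sequence. Then \eqref{SEE} has exactly one
solution $(X,b)$. It satisfies \eqref{limit}, and $\sup_t|X^n_t-X_t|\to0$ in
probability. If $\rho$ is constant, then $X^n_t\to X_t$ in $L^2$ for every $t$.
\end{lem}

\begin{proof}
\emph{Step 1: weak limits.} Pass to a subsequence such that $b^n\to b$ weakly in
$\LL$. Let $v\in\mathcal D$ and let $\zeta$ be a bounded random variable. By
\eqref{decomp}, the function $t\mapsto\E[\zeta\<X^n_t,v\>]$ is the sum of a
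pointwise convergent sequence and a sequence that is bounded in $BV[0,T]$. The
$\sigma$-field generated by all $X^n_t$ is countably generated. Hence Helly's
theorem, $(H0)$ and a diagonal argument give a further subsequence such that
$$X^n_t\to\bar X_t\quad\text{weakly in }L^2(\Omega;H)\text{ for every }t.$$
The map $t\mapsto\bar X_t$ is bounded, and it is strongly measurable by Pettis'
theorem. Put
$$\Delta(\tau,s_1)=\int_0^T\|\bar X_{[t]}-\bar X_t\|_{L^2(\Omega;H)}\d t.$$
The mean of $\Delta(\tau,s_1)$ over $s_1\in(0,\tau]$ is at most
$$C\tau+\frac1\tau\int_0^\tau\!\!\int_\tau^T
\|\bar X_{t-u}-\bar X_t\|_{L^2(\Omega;H)}\d t\,\d u.$$
This tends to $0$ with $\tau$, by continuity of translations in $L^1$.

\emph{Step 2: convergence at fixed times.} Given $\ee$, apply Lemma \ref{L2} to
the weak limit $b$. Choose first $\delta$, and then $\tau$ and $s_1$, so that
\begin{equation}\label{choice}
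C_F\delta\le\ee,\qquad C_\delta\big(\tau+\Delta(\tau,s_1)\big)\le\ee.
\end{equation}
Take $\sigma=t$ in Lemma \ref{L3}. Its right-hand side is affine in
$(X^n,b^n)$, so we can pass to the weak limits. We obtain
\begin{equation}\label{first}
\limsup_n\E\,w_t|X^n_t-Z_t|^2+\E\int_0^tw_s\|b_s-B(Y_s)\|^2\d s\le C\ee.
\end{equation}
Together with \eqref{weight}, this gives for all $u,\lambda>0$
$$\limsup_n\P(|X^n_t-Z_t|>\lambda)\le p(u)+\frac{C\ee}{u\lambda^2}.$$
Since $\ee$ and $u$ are arbitrary, $(X^n_t)$ is Cauchy in probability. It is
bounded in $L^2$, so $X^n_t\to\bar X_t$ in $L^1$. If $\rho$ is constant,
\eqref{first} gives convergence in $L^2$ and $\E|\bar X_t-Z_t|^2\le C\ee$.

\emph{Step 3: uniform convergence.} We can now estimate both integrals in
Lemma \ref{L3} uniformly in $\sigma$. By Step 2 and \eqref{choice},
$$\limsup_n\E\int_0^T|z_t|\,|X^n_{[t]}-X^n_t|\d t\le\ee.$$
By \eqref{first} we have $\E\int_0^Tw\|B(Y)-c\|^2\d t\le C\ee$. Moreover,
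$$\|b^n-c\|^2-\|b^n-B(Y)\|^2\le2\|b^n-c\|\,\|B(Y)-c\|.$$
Hence the right-hand side in Lemma \ref{L3} is at most $C\sqrt\ee+o(1)$. With
$\sigma=\inf\{t:|X^n_t-Z_t|>\lambda\}\wedge T$ we get
\begin{equation}\label{second}
\limsup_n\P\Big(\sup_t|X^n_t-Z_t|>\lambda\Big)\le p(u)+\frac{C\sqrt\ee}{u\lambda^2}.
\end{equation}
So $X^n$ converges uniformly in probability to an adapted process $X$, and so
does $Z$ as $\ee\to0$. The jumps of $Z$ are at most $C_\delta\tau\le\ee$, so $X$
is continuous. Clearly $X_0=\xi$, and $\E\sup_t|X_t|^2<\infty$ by Fatou's lemma.
Property \eqref{limit} follows from \eqref{weight}, \eqref{first},
Lemma \ref{L2}(a),(b) and the definition of $Z$.

\emph{Step 4: $(X,b)$ is a solution.} Fix $(y,z)\in A$. The quadratic variation
of $\int_0^\cdot\<X^n-X,b^n\d W\>$ tends to $0$ in probability. Therefore
$$\Lambda^{y,z}(X^n,b^n)-\Lambda^{y,z}(X,b^n)\to0$$
uniformly in probability. By \eqref{approx}, along a subsequence
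$\Lambda^{y,z}(X,b^n)-L^n\to0$ almost everywhere on $\Omega\times[0,T]$. By
Mazur's lemma, suitable convex combinations of the tails of this subsequence of
$(b^n)$ converge to $b$ in $\LL$. The map $\Lambda^{y,z}(X,\cdot)$ is affine and
continuous in probability. So $\Lambda^{y,z}(X,b)$ is an almost everywhere limit
of nondecreasing processes. Being continuous, it is nondecreasing.

\emph{Step 5: uniqueness.} Let $(X',b')$ be any solution. Since $X'$ is
continuous, $\E\int_0^T|X'_{[t]}-X'_t|\d t\to0$ as $\tau\to0$, uniformly in
$s_1$. We may therefore choose the parameters in Step 2 so that \eqref{choice}
also holds with the constants belonging to $(X',b')$, and so that
$$C_\delta\,\E\int_0^T|X'_{[t]}-X'_t|\d t\le\ee.$$
Then the proof of \eqref{second} applies to the constant sequence $(X',b')$
with the same $Z$. Hence $X'=X$. By Lemma \ref{L1}, the continuous martingale
$\int_0^\cdot P_F(b-b')\d W$ has finite variation for every admissible $F$. So
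$b'=b$ by $(H0)$.

The argument applies to every subsequence of the original sequence. Hence the
whole sequence converges.
\end{proof}

It remains to produce one approximating sequence. For the scheme \eqref{Euler}
and $t\in[kh,(k+1)h)$ put
$$X^h_t=x_k+b_k(W_t-W_{kh}),\qquad b^h_t=b_k,\qquad
\pi^h_t=((k+1)h-t)\|b_k\|^2.$$

\begin{lem}\label{L5}
If $(H3)$ holds, then $(X^h,b^h)$ satisfies \eqref{bound} for small $h$, and it
is an approximating sequence as $h\to0$.
\end{lem}

\begin{proof}
Let $y\in H$ and $d_k=|X^h_{kh-}+\epsilon_k-y|^2-|X^h_{kh-}-y|^2$, so that
$|d_k|\le h^2(2+|X^h_{kh-}-y|^2)$. Between grid points, the decrease of $\pi^h$
cancels the It\^o correction. Therefore
\begin{equation}\label{id}
\begin{split}
|X^h_t-y|^2+\pi^h_t={}&|\xi-y|^2+2\int_0^t\<X^h-y,b^h\d W\>\\
&+\sum_{1\le k\le t/h}\big(h\|b_k\|^2-2h\<a_k,x_k-y\>-h^2|a_k|^2+d_k\big).
\end{split}
\end{equation}
For $y=x_*$, condition $(H3)$ gives
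$$\|b_k\|^2-2\<a_k,x_k-x_*\>\le-\kappa\|b_k\|^2+K(1+|x_k|^2).$$
For small $h$ it follows by induction that $x_k$ and $b_k$ are square
integrable. Gronwall's lemma then bounds
$\sup_t\E|X^h_t|^2+\E\,h\sum_{kh\le T}\|b_k\|^2$ by $C(1+\E|\xi|^2)$. The
Burkholder--Davis--Gundy inequality gives \eqref{bound}.

Now let $(y,z)\in A$ and $g=g^{y,z}$. By \eqref{id}, the decomposition
\eqref{approx} holds with
\begin{align*}
L^h_t&=h\sum_{1\le k\le t/h}\big(g(x_k,b_k)-\|b_k\|^2+2\<a_k,x_k-y\>+h|a_k|^2\big),\\
r^h_t&=\int_0^tg(X^h_s,b^h_s)\d s-\sum_{1\le k\le t/h}\big(hg(x_k,b_k)+d_k\big).
\end{align*}
The process $L^h$ is nondecreasing by $(H2)$. The bounds just proved imply
$$\E\int_0^T\big(\pi^h_t+|X^h_t-x_{\lfloor t/h\rfloor}|^2\big)\d t
+\E\sum_k|d_k|+h^2\,\E\max_k\|b_k\|^2=O(h).$$
Since $g$ is the sum of a quadratic function of $x$ and an affine function of
$b$, we obtain $\E\sup_t|r^h_t|=O(\sqrt h)$.
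\end{proof}

\noindent\textbf{Proof of Theorem \ref{T1}.}
(1) Uniqueness: apply Lemma \ref{L4} to the constant sequence given by a
solution.

(2) Existence: Lemmas \ref{L4} and \ref{L5} give a solution and the convergence
of the scheme. Estimate \eqref{bound} follows from Fatou's lemma and weak lower
semicontinuity.

If $\rho$ is constant, then $(I+hA)^{-1}$ and $B\circ(I+hA)^{-1}$ are Lipschitz
for small $h$, so we may take $\epsilon_k=0$. For two schemes put
$$u_k=\E\big(|x_k-x'_k|^2+h\|b_k-b'_k\|^2\big).$$
Then $(1-\rho h)u_k\le u_{k-1}$ by $(H2)$. Letting $h\to0$ gives the estimate
for two solutions.

(3) Stability: increasing $\rho_n(y_n,z_n)$ preserves the monotonicity in
Definition \ref{D1}, so we may assume $\rho_n(y_n,z_n)\to\rho(y,z)$. Let $L^n$
be the process $\Lambda^{y_n,z_n}(X^n,b^n)$ formed with $B_n$ and $\rho_n$. By
the assumed bounds and the Burkholder--Davis--Gundy inequality,
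$\Lambda^{y,z}(X^n,b^n)-L^n$ is negligible. So Lemma \ref{L4} applies with
$\pi^n=0$.

(4) Markov property: by (3) with $A_n=A$ and $B_n=B$, solutions depend
continuously on the initial value. Hence $P_tf(x)=\E f(X^x_t)$ preserves
$C_b(\overline{D(A)})$. The solution started from $x$ at time $s$ is a limit of
Euler schemes. It is therefore independent of $\F_s$, and after a time shift it
has the law of $X^x$. By uniqueness, the solution $X'$ started at time $s$ from
an $\F_s$-measurable $\zeta$ with finitely many values satisfies
$\E[f(X'_t)|\F_s]=P_{t-s}f(\zeta)$. Now let $\zeta\to X_s$ in $L^2$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{C1}.}
Let $0<\theta<1$. Dividing \eqref{theta} by $\theta$ gives $(H2)$ with
$\rho=K/\theta$. Fix $x_*\in D(A)$ and $\kappa>0$ with $1+\kappa<1/\theta$. Then
$$(1+\kappa)\|B(x)\|^2\le\theta^{-1}\|B(x)-B(x_*)\|^2+C
\le2\<a,x-x_*\>+C(1+|x|^2).$$
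This is $(H3)$, so Theorem \ref{T1} applies.

For $\theta=1$ let $H=U=\bigoplus_{k\ge1}\R^{n_k}$, with dimensions $n_k$ to be
chosen. On the $k$-th block set
$$(Ax)^k=\tfrac12k^8x^k,\qquad
B(x)^k=\big(k^4|x^k|+k^{-1}\big)\,n_k^{-1/2}\,I_{n_k}.$$
The operator $A$ is nonnegative and self-adjoint on its natural domain, and
$B(x)$ is Hilbert--Schmidt there. Moreover,
$$\|B(x)-B(y)\|^2\le\sum_kk^8|x^k-y^k|^2=2\<Ax-Ay,x-y\>.$$
So $(H0)$--$(H2)$ hold with $\rho=0$. Suppose there is a solution with $\xi=0$.
By \eqref{limit}, each block $X^k$ solves the corresponding finite-dimensional
equation, whose coefficients are Lipschitz. For that equation,
$R=|X^k|^2$ satisfies
\begin{equation}\label{R}
R_t=\int_0^t\big(2k^3\sqrt{R_s}+k^{-2}\big)\d s+M_t,\qquad
\d\<M\>_t=\frac4{n_k}R_t\big(k^4\sqrt{R_t}+k^{-1}\big)^2\d t,
\end{equation}
where $M$ is a martingale. For fixed $k$, $\sup_{t\le1}\E R_t^2$ is bounded
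uniformly in $n_k$. Hence $M^*=\sup_{t\le1}|M_t|\to0$ in probability as
$n_k\to\infty$. Inserting $R_s\ge k^{-2}s-M^*$ into \eqref{R} gives
$$R_t\ge2k^3\int_0^t(k^{-2}s-M^*)_+^{1/2}\d s-M^*.$$
As $M^*\to0$, the right-hand side tends to $\frac43k^2t^{3/2}$, uniformly on
$[0,1]$. We can therefore choose $n_k$ such that $R_t\ge k^2t^{3/2}-1$ on
$[0,1]$ with probability at least $1-2^{-k}$. By the Borel--Cantelli lemma,
almost surely $|X^k_t|\to\infty$ as $k\to\infty$ for all $t\in(0,1]$. This
contradicts $X_t\in H$. \qed

\section{Application to examples}

In this section $\mathcal O\subset\R^d$ is a bounded open set. We begin with
gradient flows, and show that the usual stochastic variational inequality
determines the solution.

\begin{exa}[Stochastic gradient flows]\label{E1}
Let $\varphi:H\to[0,\infty]$ be proper, convex and lower semicontinuous, with
$A=\partial\varphi$ normalized by $(H0)$. Let $B:H\to L_2(U;H)$ be Lipschitz.
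Then \eqref{SEE} has a unique solution $(X,B(X))$. Moreover, $X$ is the only
progressively measurable element of $L^2(\Omega\times[0,T];H)$ such that, for
almost every $t$,
\begin{equation}\label{SVI}
\begin{split}
\E|X_t-Q_t|^2+2\E\int_0^t\varphi(X)\d s\le{}&\E|\xi-Q_0|^2+2\E\int_0^t\varphi(Q)\d s\\
&+\E\int_0^t\big(\|B(X)-\beta\|^2-2\<G,X-Q\>\big)\d s
\end{split}
\end{equation}
whenever $Q=Q_0+\int_0^\cdot G\,\d s+\int_0^\cdot\beta\,\d W$ is an It\^o process
with square integrable $Q_0$, $G$ and $\beta$.
\end{exa}

\begin{proof}
The first claim is Corollary \ref{C1}. Let $\varphi_\lambda\uparrow\varphi$ be
the Moreau--Yosida approximation, and let $X^\lambda$ solve the equation with
the Lipschitz operator $\nabla\varphi_\lambda$ in place of $A$. By It\^o's
formula, $X^\lambda$ satisfies \eqref{SVI} with $\varphi_\lambda(X^\lambda)$ on
the left, and the left-hand side of \eqref{bound} stays bounded as
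$\lambda\to0$. For $(y,z)\in A$ we have $\nabla\varphi_\lambda(y+\lambda z)=z$.
So Theorem \ref{T1}(3) gives $X^\lambda_t\to X_t$ in $L^2$. We replace
$\varphi_\lambda$ on the left by $\varphi_{\lambda'}$ with $\lambda'\ge\lambda$,
and let first $\lambda\to0$ and then $\lambda'\to0$. This proves \eqref{SVI}.

Suppose that $X'$ also satisfies \eqref{SVI}. A constant $Q$ shows that
$\E\int_0^T\varphi(X')\d t<\infty$. Take the test process from Step 2 of
Lemma \ref{L4}, with $b=B(X)$. Let $o$ be the barycentre of the points $y_i$
defining $F$. By convexity, $\varphi\le C_F$ on a neighbourhood of $o$ in $o+F$.
For $\lambda\in(0,1)$ put
$$\hat Z_t=Y_0+\int_0^tc\,\d W-\int_0^t1_{\{s\ge s_1\}}z_s\d s,\qquad
Q=(1-\lambda)\hat Z+\lambda o.$$
On $[s_k,s_{k+1})$, $k\ge1$, we have $\hat Z_t=Z_t+(s_{k+1}-t)z_k$. By
\eqref{scheme}, it follows that $\hat Z=\hat Y+\hat N$, where $\hat Y$ lies on
the segment $[Y_{k-1},Y_k]$, $\hat N\in F$ and $|\hat N|\le3\delta$. On the first
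cell the same holds with $\hat Y=Y_0$.

Lemma \ref{L2}(b) and the subgradient inequality give
$\varphi(\hat Y)\le\varphi(Y)+C_\delta\tau$. If $\delta$ is small in terms of
$F$ and $\lambda$, convexity therefore yields
$$\varphi(Q)\le(1-\lambda)\varphi(Y)+C_F\lambda+C_\delta\tau.$$
For $t\ge s_1$ we have $G=-(1-\lambda)z$ and
$$\<z,X'-Q\>\le\varphi(X')-\varphi(Y)+\lambda\<z,Y-o\>+3\delta|P_Fz|+C_\delta\tau.$$
The second and third error terms here are controlled by \eqref{dir} and
Lemma \ref{L2}, and the first by $\<z,Y-o\>\le e_F(Y,z)$. Inserting these bounds
into \eqref{SVI}, and using $\varphi\ge0$, we get
$$\E|X'_t-Q_t|^2\le\E|\xi-Q_0|^2+\E\int_0^t\|B(X')-(1-\lambda)c\|^2\d s
+C_F(\lambda+\delta)+C_\delta\tau.$$
Choose $\lambda$ after $F$ and before $\delta$, so that
$\lambda(C_F+|o|)\le\ee$. As $\ee\to0$ along a sequence, $Q_t\to X_t$ in $L^2$
and $c\to B(X)$ in $\LL$. Hence, for almost every $t$,
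$$\E|X'_t-X_t|^2\le\E\int_0^t\|B(X')-B(X)\|^2\d s.$$
Gronwall's lemma gives $X'=X$.
\end{proof}

\begin{rem}
(1) Let $H=L^2(\mathcal O)$, and let $\varphi$ be the lower semicontinuous hull
of $\int_{\mathcal O}|\nabla u|\,\d x$, defined on $H^1_0(\mathcal O)$ or on
$H^1(\mathcal O)$. We obtain the stochastic total variation flow on an arbitrary
$\mathcal O$ with arbitrary Lipschitz noise. In \cite{BR} the domain is convex
and the noise is linear and spatially regular.

(2) Let $H=H^{-1}(\mathcal O)$, and let $\varphi$ be the lower semicontinuous
hull of $\int_{\mathcal O}j(u)\d x$, where $j:\R\to[0,\infty]$ is any convex
lower semicontinuous function with $j(0)=0$. This gives stochastic porous
media, fast diffusion and Stefan equations in the sense of Definition \ref{D1},
without the conditions on the domain, range and growth of $\partial j$ under
which strong solutions are obtained in \cite{BDR2}.

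(3) Mosco convergence of convex functionals implies graph convergence of their
subdifferentials \cite{At}. So Theorem \ref{T1}(3) applies to the singular
limits and homogenization problems of the kind studied in \cite{GT2}, with no
compatibility condition on the noise.
\end{rem}

The next two examples are hyperbolic.

\begin{exa}[Wave equation with friction]
Let $j:\R\to[0,\infty)$ be convex with $j(0)=0$. Let $\sigma:\R\to\R$ satisfy
$\sigma(0)=0$ and, for some $\theta\in(0,1)$,
$$|\sigma(r)-\sigma(s)|^2\le
4\theta\Big(j(r)+j(s)-2j\big(\tfrac{r+s}2\big)\Big)+K|r-s|^2.$$
Then, for a real Brownian motion $W$, the system
$$\d u=v\,\d t,\qquad\d v+\big(-\Delta u+\partial j(v)\big)\d t\ni\sigma(v)\d W$$
is well posed in $H=H^1_0(\mathcal O)\times L^2(\mathcal O)$. For instance, one
may take $j(r)=|r|+\cosh r-1$ and $\sigma(r)=\lambda\sinh(r/2)$ with
$|\lambda|<2$, in any dimension.
\end{exa}

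\begin{proof}
Let $J(v)=\int_{\mathcal O}j(v)\d x$ on $H^1_0$, and let
$\partial J(v)\subset H^{-1}$ be its subdifferential. For $u,v\in H^1_0$ define
$$A(u,v)=\{(-v,a):a\in L^2,\ a+\Delta u\in\partial J(v)\},\qquad
B(u,v)=(0,\sigma(v)).$$
In the monotonicity pairing of two elements of $A$ the wave terms cancel. By the
subgradient inequalities at $v$ and $v'$, tested with the midpoint, what remains
is at least
$$2\Big(J(v)+J(v')-2J\big(\tfrac{v+v'}2\big)\Big).$$
This gives monotonicity and \eqref{theta}. To solve the resolvent equation with
datum $(u_0,v_0)$, minimize
$$\|v-v_0\|_{L^2}^2+\|\nabla(u_0+hv)\|_{L^2}^2+2hJ(v)$$
over $v\in H^1_0$ and put $u=u_0+hv$. Finally, $D(A)$ contains all pairs of test
functions, so it is dense. Corollary \ref{C1} applies.
\end{proof}

\begin{exa}[Perfect plasticity]
Let $\mathbb S$ be the space of symmetric $d\times d$ matrices, and let
$\mathcal K\subset\mathbb S$ be a closed convex neighbourhood of $0$, with normal
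cone $N_{\mathcal K}$. Write $Dv$ for the symmetric gradient. The
Prandtl--Reuss system
$$\d v=\operatorname{div}\sigma\,\d t+B(v,\sigma)\d W,\qquad
\dot\sigma+N_{\mathcal K}(\sigma)\ni Dv,$$
with clamped boundary in the weak form given below (cf.\ \cite{DL}), is well
posed in $H=L^2(\mathcal O;\R^d\times\mathbb S)$ for every Lipschitz $B$ and
every initial value with $\sigma_0\in\mathcal K$ almost everywhere.
\end{exa}

\begin{proof}
Let $\Sigma$ be the set of $\sigma\in L^2(\mathcal O;\mathbb S)$ with values in
$\mathcal K$ and $\operatorname{div}\sigma\in L^2$. For $\sigma\in\Sigma$, let
$A(v,\sigma)$ consist of the pairs $(-\operatorname{div}\sigma,g)\in H$ such that
$$\<g,\sigma'-\sigma\>_{L^2}\le\<v,\operatorname{div}(\sigma'-\sigma)\>_{L^2},
\qquad\sigma'\in\Sigma.$$
Adding two such inequalities shows that $A$ is monotone. To solve the resolvent
equation with datum $(v_0,\sigma_0)$, minimize
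$$\|\sigma-\sigma_0\|_{L^2}^2+\|v_0+h\operatorname{div}\sigma\|_{L^2}^2$$
over $\Sigma$ and put $v=v_0+h\operatorname{div}\sigma$. Since
$D(A)\supset H^1_0\times\Sigma$, condition $(H0)$ holds and $\overline{D(A)}$ is
the stated set of initial values. Corollary \ref{C1} applies.
\end{proof}

Our last example uses local monotonicity. Let $V$ and $H$ be the closures of the
solenoidal test fields in $H^1_0(\mathcal O;\R^d)$ and $L^2(\mathcal O;\R^d)$,
and write $\|u\|_V=\|\nabla u\|_{L^2}$. Let $J:V\to[0,\infty]$ be convex and
lower semicontinuous with $J(0)=0$. Assume that $J$ is finite at some nonzero
multiple of each solenoidal test field. Fix $\nu>0$. For $u\in V$ with
$J(u)<\infty$, let $A(u)$ be the set of $a\in H$ such that
\begin{equation}\label{NS}
\<a,v-u\>\le\int_{\mathcal O}
\big(\nu\nabla u:\nabla(v-u)+(u\cdot\nabla)u\cdot(v-u)\big)\d x+J(v)-J(u),
\quad v\in V.
\end{equation}
The choice $J=0$ gives the Navier--Stokes equation, and
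$J(u)=\int_{\mathcal O}|Du|\,\d x$ gives a Bingham fluid.

\begin{exa}[Viscoplastic fluids with gradient noise]
Let $d=2$, or let $d=3$ and assume that $J(u)<\infty$ implies $|Du|\le1$ almost
everywhere. Suppose that $B:V\to L_2(U;H)$ satisfies
$$\|B(u)-B(v)\|^2\le2\theta\nu\|u-v\|_V^2+K|u-v|^2$$
for some $\theta<1$. Then $(H0)$--$(H3)$ hold, and \eqref{SEE} has a unique
solution.
\end{exa}

\begin{proof}
Condition $(H1)$ is the existence theorem for coercive variational inequalities
with a pseudo-monotone operator \cite[Chapter 2, \S8]{Li}. Taking $v=0$ in
\eqref{NS} gives $\<a,u\>\ge\nu\|u\|_V^2$, and hence $(H3)$ with $x_*=0$. For
$(u,a),(y,z)\in A$,
$$\<a-z,u-y\>\ge\nu\|u-y\|_V^2-\int_{\mathcal O}|Dy|\,|u-y|^2\d x.$$
For $d=2$, Ladyzhenskaya's inequality gives $(H2)$ with
$\rho=C(1+\|y\|_V^2)\le C(1+e(y,z))$. For $d=3$ we can take $\rho$ constant.

To check $(H0)$, let $v$ be a solenoidal test field with $J(v)<\infty$, and
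solve $u_h+ha_h=v$. Then $|u_h|\le|v|$, and \eqref{NS} gives
$|v-u_h|^2\le C_vh$. So $v\in\overline{D(A)}$. These fields span a dense
subspace, and $0\in D(A)$.
\end{proof}

\section{Appendix: Relation to the variational framework}

Let $V\subset H\subset V^*$ be a Gelfand triple, let $\mathbf A:V\to V^*$ be
hemicontinuous, and let $B:V\to L_2(U;H)$. Suppose that for some $\alpha>1$,
$\beta\ge0$, $\nu>0$ and $\rho_0\ge0$,
\begin{align*}
\|B(u)-B(v)\|^2&\le2\,{}_{V^*}\<\mathbf Au-\mathbf Av,u-v\>_V+(K+\rho_0(v))|u-v|^2,\\
\|B(v)\|^2+\nu\|v\|_V^\alpha&\le2\,{}_{V^*}\<\mathbf Av,v\>_V+K(1+|v|^2),\\
\|\mathbf Av\|_{V^*}^{\alpha/(\alpha-1)}+\rho_0(v)&\le K(1+\|v\|_V^\alpha)(1+|v|^\beta),\\
\|B(v)\|^2&\le K(1+|v|^2+\|v\|_V^\alpha).
\end{align*}
Up to the sign of the drift, these are the hypotheses of \cite{LR} for
coefficients independent of $(t,\omega)$. The one difference is that \cite{LR}
does not allow the term $\|v\|_V^\alpha$ in the last line.

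Let $A=\{(v,\mathbf Av):v\in V,\ \mathbf Av\in H\}$. Then $(H2)$ and $(H3)$ hold
with $x_*=0$ and a larger $K$. If $\rho_0=0$, condition $(H1)$ is the
Browder--Minty theorem. If $V\subset H$ is compact, then $\mathbf A$ is
pseudo-monotone \cite{Liu}, and $(H1)$ follows from the surjectivity of bounded
coercive pseudo-monotone operators \cite[Chapter 2]{Li}.

In either case, let $v\in V$ and solve $v_h+h\mathbf Av_h=v$. Testing with $v_h$
bounds $|v_h|$. Testing with $v_h-v$ and using Young's inequality then gives
$|v_h-v|^2\le C_vh$. So $D(A)$ is dense and Theorem \ref{T1} applies.

Finally, the It\^o formula of \cite{KR} gives \eqref{strong} for every
variational solution, with $a=\mathbf AX$ and the duality pairing in place of
the inner product. Hence the solutions constructed in \cite{KR,LR} coincide with
ours whenever both theories apply.

\end{document}
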